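\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[capitalize]{cleveref}
\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{que}[equation]{Question}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cQ{\mathcal Q}
\def\cY{\mathcal Y}
\def\ve{\varepsilon}
\def\vf{\varphi}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\hyp}{\operatorname{hyp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title{Spectral gaps and F\o{}lner sets in strata of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

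\begin{abstract}
The action of $\SL_2(\R)$ on a component of a stratum of translation surfaces has a spectral gap with respect to the Masur--Veech measure.
Yoccoz conjectured that this gap is uniform over all strata.
We show that it is not: on the hyperelliptic components of genus $g$, the first positive eigenvalue of the foliated Laplacian is $O(g^{-1/2})$.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

This article is about the dependence of the spectral gap of the Teichm\"uller flow on the genus.
Let $M$ be a connected component of a stratum of translation surfaces of area one, and let $\nu$ be its Masur--Veech probability measure.
The group $G=\SL_2(\R)$ acts ergodically on $(M,\nu)$.
We write $K=\SO(2)$ and $a_t=\operatorname{diag}(e^t,e^{-t})$.
The orbits of $G$ foliate $K\backslash M$ by surfaces of curvature $-1$,
and the Laplacians of the leaves define the \emph{foliated Laplacian} $\Delta$,
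a non-negative self-adjoint operator on the $K$-invariant functions in $L^2(M,\nu)$.
Denote its min-max values by $0=\lambda_0(M)\le\lambda_1(M)\le\dots$
Avila, Gou\"ezel, and Yoccoz \cite{AGY} proved that $\lambda_1(M)>0$.
Avila and Gou\"ezel \cite{AG} then showed that the bottom of the essential spectrum satisfies
\begin{align}\label{ess}
  \lambda_{\ess}(M) \ge 1/4.
\end{align}
In particular, every $\lambda_j(M)<1/4$ is an eigenvalue of finite multiplicity.

Yoccoz conjectured that the Masur--Veech measures have a \emph{uniform spectral gap}, that is,
\begin{align}\label{yoc}
  \inf_M\lambda_1(M) > 0,
\end{align}
where $M$ runs over the components of all strata; see the introduction of \cite{MW}.
A sharp form of the conjecture, with the lower bound $1/4$, is discussed in \cite{AG} and recorded in \cite{FM} and \cite[Conjecture 1.3]{Ma}.
We are concerned with the weak form \eqref{yoc}.
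It corresponds to Selberg's $3/16$ theorem rather than to his eigenvalue conjecture,
and the mere existence of eigenvalues below $1/4$ would not affect it.

Two earlier results come closest to \eqref{yoc}.
Magee \cite[Theorem 1.4]{Ma} proved a uniform gap for the congruence covers of a fixed component $M$, of level prime to some integer.
His bound depends on $M$.
In the opposite direction, there are Teichm\"uller curves of growing genus with arbitrarily small gap,
see \cite{AG} and the explicit examples of Matheus and Weitze-Schmith\"usen \cite{MW}.
Their measures are singular with respect to the Masur--Veech measures and give no information on \eqref{yoc}.

We disprove \eqref{yoc}.
Recall from \cite{KZ} that there are two \emph{hyperelliptic components} in each genus $g\ge2$,
namely $\cH^{\hyp}(2g-2)$ and $\cH^{\hyp}(g-1,g-1)$.

\begin{thm}\label{main}
There are constants $g_0,c_0,C_0>0$ such that both hyperelliptic components $M$ of any genus $g\ge g_0$ satisfy
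\begin{align*}
  \lambda_1(M) \le \frac{C_0}{\sqrt g}.
\end{align*}
More generally, $\lambda_j(M)\le C_0j^{1/4}g^{-1/2}<1/4$ for all $1\le j\le c_0g^2/(\log g)^4$.
\end{thm}

Thus the gap closes at a polynomial rate, and almost $g^2$ eigenvalues tend to zero together with it.
It follows that neither the gap in Magee's theorem nor the rate of mixing in \cite{AGY} can be chosen independently of the stratum.

\begin{cor}\label{cover}
Let $M$ be a hyperelliptic component of sufficiently large genus $g$. Then we have:
\begin{enumerate}
\item\label{cova}
Any connected finite cover $M'$ of $M$ satisfies $\lambda_1(M')\le C_0/\sqrt g$.
\item\label{covb}
There is a smooth, compactly supported, $K$-invariant function $f$ on $M$ of mean zero such that
\begin{align*}
  \liminf_{t\to\infty}\; e^{4C_0t/\sqrt g}\int_M (f\circ a_t)f\,d\nu > 0.
\end{align*}
\end{enumerate}
\end{cor}

The geometric reason for \cref{main} is that $M$ contains many sets which are almost invariant under large balls in $G$.

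\begin{thm}\label{sets}
There is a constant $C_1\ge1$ with the following property.
If $M$ is a hyperelliptic component of sufficiently large genus $g$ and $1\le m\le g/50$ is an integer,
then $M$ contains at least $(g/50m)^2$ pairwise disjoint sets $A$ of positive measure such that
\begin{align*}
  \nu(hA\setminus A) \le C_1\frac{t+\log g}{\sqrt m}\,\nu(A)
  \hspace{3mm}\text{for all $t\ge0$ and $h\in Ka_tK$.}
\end{align*}
\end{thm}

Our strategy has a parallel in the work of Ballmann, Matthiesen, and Polymerakis \cite{BMP} on Riemannian coverings, which in turn builds on Buser's \cite{Bu}.
They pass between the bottom of the spectrum and F\o{}lner sets of a discrete action by way of sets $A$ whose $r$-neighborhood $A^r$, for large $r$, is hardly larger than $A$ with respect to a renormalized volume \cite[Lemma 3.1]{BMP}.
A lower bound on the essential spectrum controls what happens at infinity.
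Their theorems do not apply here, since $\Delta$ is not elliptic and no covering is given, but we use sets of a similar kind.
We pass from the F\o{}lner sets to the spectrum.

The discrete action is that of $\Z^2$ on itself, and it arises as follows.
A generic surface in $M$ is a double cover of a flat sphere with $n=2g+1$ or $n=2g+2$ poles.
Its Delaunay triangulation has at most one \emph{central} triangle on this sphere, one which divides the poles into three groups of fewer than $n/2$ poles each.
The sizes of the groups form a point in a plane lattice.
Along the Teichm\"uller flow, this point moves by translations, and steps of size $j$ turn out to occur at a rate $O(j^{-3/2})$.
F\o{}lner boxes in the lattice then give the sets in \cref{sets}, and \eqref{ess} turns the resulting spectrum into eigenvalues.

\begin{rems}
1) The tree structure of surfaces in hyperelliptic components is well known, see e.g.\;Delecroix and Ulcigrai \cite{DU}.
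Our computation of volumes by cutting along saddle connections is in the tradition of Eskin, Masur, and Zorich \cite{EMZ}.
Its quantitative input is due to Athreya, Eskin, and Zorich \cite{AEZ}.

2) The idea that a central triangle moves slowly goes back to Molloy, Reed, and Steiger \cite{MRS}.
They used it to show that the random flip walk on the triangulations of a convex $n$-gon needs at least of the order of $n^{3/2}$ steps to mix.
If one unit of time is counted as $n$ flips, this matches the exponent in \cref{main}.
\end{rems}

We obtain no lower bound for $\lambda_1$, and our argument is specific to hyperelliptic surfaces.

\begin{que}
Is $g^{-1/2}$ the true order of $\lambda_1$ on the hyperelliptic components?
Does \eqref{yoc} hold if these components are excluded?
\end{que}

{\bf Structure of the article.}
\cref{secpre} contains the required facts on spherical averages, volumes, and Delaunay cells, together with a product formula for surfaces which contain a given polygon.
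In \cref{seciso}, we define the sets $A$ and estimate their neighborhoods along the Teichm\"uller flow.
In \cref{secfin}, we pass from the flow to the full group and prove \cref{sets}, \cref{main}, and \cref{cover}.

\section{Preliminaries}
\label{secpre}

The letters $c$ and $C$ stand for positive absolute constants, which may change from line to line.
We write $x\asymp y$ if $cy\le x\le Cy$, and $|B|$ for the area of $B\subseteq\R^2$.

\subsection{Spherical averages}
\label{susesph}
Let $\rho$ be the representation of $G$ on $L^2(M,\nu)$. For $t\ge0$, set
\begin{align*}
  P_t = \int_K\int_K\rho(\kappa a_t\kappa')\,d\kappa\,d\kappa'.
\end{align*}
This is a self-adjoint contraction which vanishes on the orthogonal complement of the $K$-invariant functions.
On $K$-invariant functions, it is equal to $\vf_t(\Delta)$, where
\begin{align}\label{sph}
  \vf_t(s(1-s)) = \frac1{2\pi}\int_0^{2\pi}(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta)^{-s}\,d\theta
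\end{align}
is the spherical function, see \cite{He} and \cite[Section 3]{AG}.
Here $s\in[0,1/2]$ or $\operatorname{Re}s=1/2$.

For real $s$, the integral is convex in $s$ and symmetric under $s\mapsto1-s$. Hence it is non-increasing on $[0,1/2]$.
If $\lambda=s(1-s)$, then $\operatorname{Re}s\ge\min\{\lambda,1/4\}$.
Since the mean of $|\cos\theta|^{-1/2}$ is at most $2$, we get
\begin{align}\label{sph2}
  |\vf_t(\lambda)| \le 2e^{-2t\min\{\lambda,1/4\}}
  \hspace{3mm}\text{for all $\lambda\ge0$.}
\end{align}

\subsection{Hyperelliptic surfaces}
\label{susehyp}
Let $n\ge3$.
Consider a half-translation sphere with $n$ cone points of angle $\pi$, called \emph{poles}, and one further distinguished point $z$ of angle $(n-2)\pi$.
Its orientation double cover is a translation surface $X$ with an involution $\iota$ of derivative $-1$.
We let $\Sigma\subseteq X$ be the preimage of $z$, and call its points \emph{singular}.
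The preimages of the poles are regular points of $X$.

Let $\cH_n$ be the moduli space of these surfaces $(X,\Sigma)$, of arbitrary area.
For $g\ge2$, we have
\begin{align*}
  \cH_{2g+1}=\cH^{\hyp}(2g-2)
  \hspace{3mm}\text{and}\hspace{3mm}
  \cH_{2g+2}=\cH^{\hyp}(g-1,g-1),
\end{align*}
where the zeros are not numbered. (Numbering them gives a finite cover, to which our results lift.)
The spaces $\cH_3$ and $\cH_4$ consist of tori with one and two marked points.
Period coordinates model $\cH_n$ on $H^1(X,\Sigma;\R^2)$, and $H_1(X,\Sigma;\Z)$ has rank $n-1$.

A saddle connection $e$ of $X$ is \emph{invariant} if $\iota e=e$.
It then projects to an arc from $z$ to a pole.
Otherwise $e$ and $\iota e$ are parallel and have disjoint interiors, and $e$ projects to a simple loop at $z$ which misses the poles.

\subsection{Renormalizing the measure}
\label{suseren}
Normalize the Lebesgue measure on $\cH_n$ so that the lattice $H^1(X,\Sigma;\Z^2)$ has covolume one.
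Let $\mu=\mu_n$ be the measure with density $e^{-\area}$, and let $V_n$ be its total mass.
The measure $\mu$ is $G$-invariant.
Under $\mu/V_n$, the area has the Gamma distribution with parameter $n-1$, and the rescaled surface of area one is independent of it and has law $\nu$.
We may therefore compute the $\nu$-measure of scale invariant sets with $\mu/V_n$.
The advantage of $\mu$ is that its density is multiplicative under gluing.

For $k\ge2$, let $\cY_k$ be the space of pairs $(Y,\gamma)$, where $Y\in\cH_{k+1}$ and $\gamma$ is an oriented invariant saddle connection of $Y$.
The complement of $\gamma\cup\Sigma$ is connected, being a branched double cover of a disc with at least one branch point.
Hence $\gamma$ is primitive in $H_1(Y,\Sigma;\Z)$, and its holonomy $v$ is part of a system of integral period coordinates.
On the fiber $\cY_k(v)$ over $v\ne0$, let $\sigma_{k,v}$ be $e^{-\area}$ times the Lebesgue measure in the remaining coordinates.
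Any $h\in G$ maps $\sigma_{k,v}$ to $\sigma_{k,hv}$.
Therefore the total mass $Z_k$ of $\sigma_{k,v}$ does not depend on $v$.

We also let $\cY_1(v)$ be a single point of mass $Z_1=1$. It stands for a bare segment $\gamma$ with holonomy $v$.

We need two results of \cite{AEZ}.
The first is their formula for the volumes of strata in genus zero.
With numbered poles, it says that $\Vol\cQ_1(n-4,-1^n)=2\pi^2w(n-4)$, where $w(l)=\pi^{l+1}l!!/(l+1)!!$ times $\pi$ for odd $l$ and times $2$ for even $l$.
For the hyperelliptic components, they deduce that
\begin{equation}\label{aez1}
\begin{split}
  \Vol\cH_1^{\hyp}(2g-2) &= \frac{2\pi^{2g}}{(2g+1)!}\,\frac{(2g-3)!!}{(2g-2)!!}, \\
  \Vol\cH_1^{\hyp}(g-1,g-1) &= \frac{4\pi^{2g}}{(2g+2)!}\,\frac{(2g-2)!!}{(2g-1)!!}.
\end{split}
\end{equation}
Here the volume is $2(n-1)$ times the Lebesgue measure of the set of surfaces of area at most one.
The second result is that the Siegel--Veech constant of the saddle connections from $z$ to a given pole in $\cQ(n-4,-1^n)$ is
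\begin{align}\label{aez2}
  (n-3)\,\frac{\Vol\cQ_1(n-5,-1^{n-1})}{\Vol\cQ_1(n-4,-1^n)} \asymp n.
\end{align}
This is their formula for configurations of type I, see \cite[Section 4]{AEZ}.
Other conventions change \eqref{aez1} and \eqref{aez2} by bounded factors, which are irrelevant for us.

\begin{lem}\label{asy}
For all $n\ge3$ and $k\ge1$, we have
\begin{align*}
  V_n \asymp \pi^nn^{-5/2}
  \hspace{3mm}\text{and}\hspace{3mm}
  Z_k \asymp \pi^kk^{-3/2}.
\end{align*}
In particular, $\sum_{i+j=k}Z_iZ_j\le CZ_k$.
\end{lem}

\begin{proof}
The volumes in \eqref{aez1} are $\asymp\pi^nn^{-1/2}/n!$, and $V_n$ is obtained from them by multiplication with $(n-2)!/2$.
This is the first claim.

By the Siegel--Veech formula \cite{Ve}, the $\nu$-mean of the number of oriented invariant saddle connections with holonomy in $B\subseteq\R^2$ is $b_n|B|$, where $0<b_n<\infty$.
There are $n$ poles, so $b_n\asymp n^2$ by \eqref{aez2}.
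For surfaces of area $a$, the mean is $b_n|B|/a$, and the mean of $1/a$ under $\mu/V_n$ is $1/(n-2)$.
Hence $Z_{n-1}=b_nV_n/(n-2)\asymp nV_n$.
The last claim holds since $\sum j^{-3/2}<\infty$.
\end{proof}

\subsection{Cutting along polygons}
\label{susecut}
An \emph{empty region} in $X$ is a compact convex subset of $\R^2$ with a continuous map to $X$, whose restriction to the interior avoids $\Sigma$ and is a translation in the charts of $X$.
Its \emph{singular points} are the boundary points which are mapped to $\Sigma$.
A \emph{simple polygon} is an empty strictly convex polygon $\Pi$ whose singular points are exactly its vertices and whose interior maps injectively to the sphere $X/\iota$.
We number its sides $e_1,\dots,e_d$ counterclockwise and denote their holonomies by $v_1,\dots,v_d$.

By injectivity, the images of the sides in the sphere neither meet the image of the interior nor cross each other.
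Nor can two sides have the same image.
Indeed, a single invariant side already occupies both banks of its arc,
and a loop separates the sphere, so that $\Pi$ lies on only one side of it.
Hence each non-invariant side $e_i$ cuts off an open disc $D_i$, and these discs form the complement of the image of $\Pi$.
Let $k_i$ be the number of poles in $D_i$. Then $k_i\ge2$ by the Gauss--Bonnet formula.
If $e_i$ is invariant, we set $k_i=1$.
We call $(k_1,\dots,k_d)$ the \emph{type} of $\Pi$. It is preserved by $G$, and $k_1+\dots+k_d=n$.

We also allow $d=2$. Then $\Pi$ is an oriented saddle connection, and $k_1,k_2$ are the numbers of poles on its two sides. If it is invariant, its type is $(1,n-1)$.

The preimage of $D_i$ in $X$ is a surface bounded by $e_i$ and $\iota e_i$.
Gluing these two segments by a translation, we obtain a pair $(Y_i,\gamma_i)\in\cY_{k_i}(v_i)$.
On the sphere, this amounts to folding the boundary of $D_i$ at its midpoint.

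\begin{lem}\label{glue}
Fix a type $(k_1,\dots,k_d)$.
For any measurable function $f\ge0$ of $v=(v_1,\dots,v_d)$ and of the pairs $(Y_i,\gamma_i)$, we have
\begin{align*}
  \int_{\cH_n}\sum_\Pi f\,d\mu
  = \int e^{-2|\Pi_v|}\int f\,d\sigma_{k_1,v_1}\cdots d\sigma_{k_d,v_d}\;dv_1\cdots dv_{d-1}.
\end{align*}
The sum is over the simple polygons of the given type.
The outer integral is over the $v$ which are the counterclockwise side vectors of a convex polygon $\Pi_v$.
\end{lem}

\begin{proof}
Given $v$ and pairs $(Y_i,\gamma_i)\in\cY_{k_i}(v_i)$, slit each $Y_i$ along $\gamma_i$.
Glue the right bank to the $i$-th side of $\Pi_v$ and the left bank to the $i$-th side of $-\Pi_v$.
If $k_i=1$, glue these two sides to each other.
The involutions of the $Y_i$ and the point reflection $\Pi_v\to-\Pi_v$ define an involution of the resulting surface $X$.
The quotient is a sphere with $n$ poles, in which all vertices are identified.
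Hence $X\in\cH_n$, and this construction is inverse to the cutting described above. Clearly
\begin{align*}
  \area(X) = 2|\Pi_v| + \sum\area(Y_i).
\end{align*}

It remains to compare the Lebesgue measures.
Triangulate each $Y_i$ with vertex set $\Sigma_i$ and with $\gamma_i$ as an edge.
The two banks of $\gamma_i$ are homologous in the slit surface, since together they bound it.
The faces $\Pi_v$ and $-\Pi_v$ therefore add the same relation, and we get
\begin{align*}
  H_1(X,\Sigma;\Z) = \Big(\bigoplus H_1(Y_i,\Sigma_i;\Z)\Big)\Big/\la\gamma_1+\dots+\gamma_d\ra,
\end{align*}
where the $i$-th summand is $\Z\gamma_i$ if $k_i=1$.
Thus $v_1,\dots,v_{d-1}$, together with the fiber coordinates of the $\cY_{k_i}(v_i)$, are integral period coordinates for $X$.
Almost every surface has no non-trivial translation automorphism, so no multiplicities occur.
\end{proof}

We note two consequences of Lemmas \ref{asy} and \ref{glue}. Let $B\subseteq\R^2$ be a Borel set.
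Summing over the types with $d=2$, we get
\begin{align}\label{sad}
  \int_{\cH_n}\#\{\text{saddle connections with holonomy in $B$}\}\,d\mu \le CnV_n|B|.
\end{align}
For $(Y,\gamma)\in\cY_k$, let $N_B(Y,\gamma)$ be the number of simple triangles which have $\gamma$ as a side, lie to its right, and whose third vertex is displaced from the initial point of $\gamma$ by a vector in $B$.
Summing over the types $(1,i,j)$ with $i+j=k$ and testing against functions of the holonomy of $\gamma$, we get
\begin{align}\label{adj}
  \int N_B\,d\sigma_{k,v} \le |B|\sum_{i+j=k}Z_iZ_j \le C|B|Z_k
  \hspace{3mm}\text{for almost all $v$.}
\end{align}

\subsection{Delaunay cells}
\label{susedel}
Squares and rectangles will always have horizontal and vertical sides.
We call $X$ \emph{generic} if it has no horizontal or vertical saddle connection.
Almost every surface is generic, and the flow $a_t$ preserves genericity.
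If $X$ is generic, each closed side of an empty rectangle contains at most one singular point.
If an empty square has three or four singular points, their convex hull is called a \emph{Delaunay cell}.

We use the following results of Gu\'eritaud \cite[Proposition 2.1 and Remark 2.2]{Gu}.
He states them for surfaces with a pseudo-Anosov map, but his proofs use only genericity.
The Delaunay cells of a generic surface $X$ form a finite cell decomposition of $X$.
Along the orbit $a_tX$, the decomposition is a locally constant triangulation outside a discrete set of times.
At each of these times, the triangular cells persist, and each quadrilateral cell undergoes a \emph{flip}:
it is divided by one of its diagonals just before and by the other one just after.

The decomposition is preserved by $\iota$.
A cell which is mapped to itself is a parallelogram with invariant diagonals.
All other cells, in particular all triangles, are simple polygons.
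We call a Delaunay triangle \emph{central} if all entries of its type are less than $n/2$.

\begin{lem}\label{central}
If $T$ and $T'$ are central Delaunay triangles of a generic surface, then $T'=T$ or $T'=\iota T$.
\end{lem}

\begin{proof}
Otherwise the interior of $T'$ projects into one of the discs $D_i$ cut off by $T$.
The complement of the closure of $D_i$ is connected, misses the image of $T'$, and contains $n-k_i>n/2$ poles.
It lies in one of the discs cut off by $T'$. Hence $T'$ is not central.
\end{proof}

\section{An isoperimetric inequality along the flow}
\label{seciso}

From now on, $n$ is large. Consider the set
\begin{align*}
  \Omega = \{k\in\Z^3 \mid k_1+k_2+k_3=n,\; 0.25n\le k_1\le0.28n,\; 0.31n\le k_2\le0.34n\}.
\end{align*}
For $k\in\Omega$, we have $n/4\le k_1<k_2<k_3<n/2$.
A \emph{box of side $m$} is a subset $F\subseteq\Omega$ obtained by letting each of $k_1$ and $k_2$ run through $m$ consecutive integers.
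Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\Z^3$.
Boxes satisfy the F\o{}lner estimate
\begin{align}\label{folner}
  \#\{k\in F\mid k+j(\epsilon_p-\epsilon_q)\notin F\} \le 2m\min\{j,m\}
\end{align}
for all $j\ge1$ and $p\ne q$.

We say that a simple triangle \emph{belongs to $F$} if some permutation of its type lies in $F$.
Let $A_F\subseteq\cH_n$ be the set of generic surfaces with a Delaunay triangle which belongs to $F$.
This set is scale invariant.
By \cref{central}, disjoint boxes give disjoint sets.
For $A\subseteq\cH_n$ and $r>0$, we write
\begin{align*}
  A^r = \bigcup_{|t|\le r}a_tA.
\end{align*}
The aim of this section is the following estimate.

\begin{lem}\label{iso}
Let $F$ be a box of side $m$ and $A=A_F$. Then, for all $r>0$,
\begin{align*}
  \mu(A) \ge c\,\frac{m^2}{n^2}\,V_n
  \hspace{3mm}\text{and}\hspace{3mm}
  \mu(A^r\setminus A) \le C\,\frac{r}{\sqrt m}\,\mu(A).
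\end{align*}
\end{lem}

The proof rests on a lower bound for the number of triangles and an upper bound for the number of flips.

\begin{lem}\label{tri}
If $k_1,k_2,k_3\ge2$ have sum $n$, then
\begin{align*}
  \int_{\cH_n}\#\{\text{Delaunay triangles of type $(k_1,k_2,k_3)$}\}\,d\mu \ge cZ_{k_1}Z_{k_2}Z_{k_3}.
\end{align*}
\end{lem}

\begin{proof}
We show that a small, well shaped simple triangle is Delaunay with conditional probability at least $1/8$.
Let $U$ be the set of triangles $T$ with vertices $(0,y)$, $(x,0)$, $(s,y')$, where $1\le s\le2$ and $x,y,y'\in[s/3,2s/3]$.
In terms of side vectors, $U$ is a compact set of positive measure in $\R^4$.
Each $T\in U$ is inscribed in the square $S=[0,s]^2$.

For a side $e$ of $T$, let $R_e$ be the part of $S$ beyond $e$. Its angles at the ends of $e$ are less than $\pi$.
We can therefore choose a circular segment $D_e$ with chord $e$ such that $R_e\setminus e$ lies in the interior of $D_e$,
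and such that each chord of $D_e$ which is parallel to $e$ and meets $R_e\setminus e$ is longer than $e$.
By compactness, we may assume that $D_e$ has diameter less than an absolute constant $L_0$.
Now scale all these figures by $\ve>0$, and let $B$ be the disc of radius $L_0\ve$ about the origin.

Let $(Y,\gamma)$ be a pair whose holonomy is that of $e$, and suppose that $N_B(Y,\gamma)=0$.
We claim that the identification of $e$ with $\gamma$ extends to make $D_e$ an empty region of $Y$, and that the image of $R_e\setminus e$ misses $\gamma$.

Let a circular segment with chord $e$ grow from $e$ to $D_e$.
It stays empty until a singular point appears on its arc.
If this happens before $D_e$ is reached, then this point and $e$ span an empty triangle $T'$ whose only singular points are its vertices.
Since $\gamma$ is invariant, $T'$ and $\iota T'$ form an empty parallelogram $\psi\colon\Pi\to Y$ with the same property.
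Suppose that $\psi(x)=\psi(x+w)$ for two distinct interior points.
Then this identity holds on all of the convex set $\Pi\cap(\Pi-w)$.
In suitable affine coordinates, $\Pi=[0,1]^2$ and $w\in[0,1)^2\setminus\{0\}$.
Hence $\psi(w)=\psi(0)\in\Sigma$ although $w$ is not a vertex, which is impossible.
Thus the interior of $\Pi$ is embedded and $T'$ is simple, contrary to $N_B(Y,\gamma)=0$.
We conclude that $D_e$ is empty.

If a point of $R_e\setminus e$ were mapped to $\gamma$, then the chord through it parallel to $e$ would run along $\gamma$.
Being longer than $\gamma$, it would contain a singular point in its interior.
This is impossible as well, and the claim follows.

Now glue a surface $X$ from $T\in\ve U$ and three pairs $(Y_i,\gamma_i)\in\cY_{k_i}(v_i)$ with $N_B(Y_i,\gamma_i)=0$.
By the claim, the three regions $R_e$ map into the slit surfaces.
Hence $S$ is an empty square in $X$ whose singular points are the vertices of $T$.
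If $X$ is generic, $T$ is a Delaunay cell.
By \eqref{adj}, we can fix an absolute constant $\ve>0$ such that $\sigma_{k,v}\{N_B=0\}\ge Z_k/2$ for all $k\ge2$ and almost all $v$.
By \cref{glue}, the integral in question is then at least
\begin{align*}
  \frac18\,Z_{k_1}Z_{k_2}Z_{k_3}\int_{\ve U}e^{-2|T|}\,dv_1\,dv_2. &\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{flip}
Let $r>0$, and let $k_1,\dots,k_4\ge1$ have sum $n$.
For generic $X$, let $N(X)$ be the number of simple quadrilaterals $Q$ of $X$, of type $(k_1,\dots,k_4)$ when numbered from the lowest vertex,
such that $a_tQ$ is a Delaunay cell of $a_tX$ for some $|t|\le r$. Then
\begin{align*}
  \int_{\cH_n}N\,d\mu \le 6r\,Z_{k_1}Z_{k_2}Z_{k_3}Z_{k_4}.
\end{align*}
\end{lem}

\begin{proof}
Such a quadrilateral has one vertex in the interior of each side of its bounding rectangle.
Up to translation, its vertices are
\begin{align*}
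  (x_1W,0),\quad (W,y_1H),\quad (x_2W,H),\quad (0,y_2H),
\end{align*}
where $x_1,x_2,y_1,y_2\in(0,1)$ and where $\tau=\frac12\log(W/H)$ lies in $[-r,r]$.
Set $b=WH$, $\alpha=x_2-x_1$, and $\beta=y_1-y_2$.
The determinant of the diagonals is $2|Q|=b(1-\alpha\beta)$, and
\begin{align*}
  dv_1\,dv_2\,dv_3 = W^2H^2\,dW\,dH\,dx\,dy = b^2\,db\,d\tau\,dx\,dy,
\end{align*}
where $dx=dx_1dx_2$ and $dy=dy_1dy_2$.
We drop the condition that the rectangle be empty.
By \cref{glue}, the integral of $N$ is at most $Z_{k_1}Z_{k_2}Z_{k_3}Z_{k_4}$ times
\begin{align*}
  2r\int_{[0,1]^4}\int_0^\infty b^2e^{-b(1-\alpha\beta)}\,db\,dx\,dy
  = 4r\int_{[0,1]^4}\frac{dx\,dy}{(1-\alpha\beta)^3}.
\end{align*}
The mean of $|\alpha|^l$, and of $|\beta|^l$, is $2/((l+1)(l+2))$.
Hence the expansion of the last integrand in powers of $\alpha\beta$ may be integrated term by term.
The odd terms vanish, and we get
\begin{align*}
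  \int_{[0,1]^4}\frac{dx\,dy}{(1-\alpha\beta)^3}
  = \sum_{\text{$l\ge0$ even}}\frac{2}{(l+1)(l+2)} = 2\log2 < \frac32. &\qedhere
\end{align*}
\end{proof}

\begin{rem}
The convergence of this integral is the reason for working with squares.
For the usual Delaunay cells, which are inscribed in discs, the corresponding integral diverges once the condition of emptiness is dropped.
\end{rem}

\begin{proof}[Proof of \cref{iso}]
By \cref{central}, a surface has at most two central triangles, each with three numberings.
Lemmas \ref{tri} and \ref{asy} therefore give
\begin{align}\label{low}
  \mu(A) \ge c\sum_{k\in F}Z_{k_1}Z_{k_2}Z_{k_3} \ge cm^2\pi^nn^{-9/2} \ge cm^2n^{-2}V_n.
\end{align}

Let now $X\in A^r\setminus A$. Discarding a null set, we assume that all Delaunay cells of $X$ are triangles.
Since triangular cells persist for nearby times, there is a flip time $t\in[-r,r]$ at which the orbit of $X$ enters or leaves $A$.
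Hence $a_tX$ has a quadrilateral cell $Q$ such that one diagonal of $Q$ cuts off a triangle $T$ which belongs to $F$, while the other diagonal cuts off no such triangle.
Let $k\in F$ be the permuted type of $T$.
All entries of $k$ are larger than one, so no side of $T$ is invariant.
Therefore $\iota Q\ne Q$, and $Q$ is simple.

Let $k_q$ be the entry of $k$ which corresponds to the diagonal.
The two sides of $Q$ which are not sides of $T$ have entries $j$ and $k_q-j$, where $1\le j\le k_q/2$.
Let $k_p$ be the entry of the side of $T$ which is adjacent in $Q$ to the side with entry $j$, and let $k_o$ be the remaining entry of $k$.
Up to a dihedral permutation, $Q$ has type $(k_p,k_o,k_q-j,j)$.
The other diagonal cuts off a triangle with entries $k_p+j$, $k_o$, and $k_q-j$. Hence
\begin{align}\label{exit}
  k+j(\epsilon_p-\epsilon_q)\notin F.
\end{align}
Since $k_p,k_o,k_q-j\ge n/8$, \cref{asy} yields
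\begin{align*}
  Z_{k_p}Z_{k_o}Z_{k_q-j}Z_j \le C\pi^nn^{-9/2}j^{-3/2}.
\end{align*}
We apply \cref{flip} and sum over all $k,p,q,j$ satisfying \eqref{exit} and over the dihedral permutations.
Using \eqref{folner}, we obtain
\begin{align*}
  \mu(A^r\setminus A)
  \le Cr\pi^nn^{-9/2}\sum_{j\ge1}\frac{m\min\{j,m\}}{j^{3/2}}
  \le Cr\pi^nn^{-9/2}m^{3/2}.
\end{align*}
Comparison with \eqref{low} finishes the proof.
\end{proof}

\section{Back to the foliated Laplacian}
\label{secfin}

Almost invariance under the flow alone has no spectral consequences, since the diagonal group is amenable.
To control rotations, we use a quantitative form of the Mautner phenomenon.
Very small shears suffice for this, because the flow expands them exponentially.
Let $u_s$ be either the upper or the lower triangular unipotent matrix with off-diagonal entry $s$.

\begin{lem}\label{shear}
There is a set $E\subseteq\cH_n$ with $\mu(E)\le Cn^{-3}V_n$ such that, for any box $F$ and $|s|\le n^{-19}$, we have
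\begin{align*}
  u_s(A_F\setminus E) \subseteq A_F^{\,10\log n}
\end{align*}
up to a null set.
\end{lem}

\begin{proof}
Set $L=n^7$ and $\eta=n^{-11}$.
Let $E$ be the set of surfaces which have area larger than $n^4$,
or a saddle connection shorter than $n^{-2}$,
or a saddle connection of length at most $8L$ whose horizontal or vertical component has modulus at most $\eta$.
The mean area is $n-1$. By Markov's inequality and \eqref{sad},
\begin{align*}
  \mu(E)/V_n \le n^{-3} + Cn(n^{-4}+L\eta) \le Cn^{-3}.
\end{align*}

Let $X\notin E$.
We first show that empty squares in $X$ have side at most $L$, by an argument of Masur and Smillie \cite{MS}.
Suppose that $\psi\colon S\to X$ is an empty square of side larger than $L$.
The concentric square of side $2n^2$ is not embedded, since its area is too large.
Hence there is a vector $w$ with $0<\|w\|\le3n^2$ such that $\psi(x)=\psi(x+w)$ whenever $x$ and $x+w$ lie in $S$.
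The segments $[x,x+w]$, with $x$ within distance $L/4$ of the center of $S$, are mapped to closed geodesics.
These lie in a cylinder of height at least $L/2$.
Its circumference is at most $2n^4/L<n^{-2}$, and its boundary consists of saddle connections.
This contradicts $X\notin E$.

Assume now that $X\in A_F\setminus E$, and let $T$ be a Delaunay triangle of $X$ which belongs to $F$.
For $|s|\le n^{-19}$, the shear $u_s$ moves vectors of length at most $8L$ by at most $\eta/2$.
Hence both components of any saddle connection of $u_sX$ of length at most $4L$ have modulus at least $\eta/2$.
This applies to the sides of $u_sT$, which have length at most $2L$.
In particular, the horizontal order and the vertical order of the vertices of $u_sT$ do not depend on $s$.
The bounding rectangle $R_s$ of $u_sT$ therefore has all three vertices on its boundary, as it does for $s=0$.
Its side lengths lie in $[\eta/2,2L]$.

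We claim that $R_s$ is empty for all $|s|\le n^{-19}$.
This holds for $s=0$, since $R_0$ lies in an empty square, and it is a closed condition on $s$.
Suppose that $R_s$ is empty.
Each of its closed sides contains a vertex of $u_sT$.
A further singular point on its boundary would thus give a horizontal or vertical saddle connection of length at most $2L$, which does not exist.
So the three vertices are the only singular points of $R_s$, and $R_{s'}$ is empty for $s'$ near $s$.
The claim follows by connectedness.

There is a time $\tau$ with $|\tau|\le\frac12\log(4L/\eta)\le10\log n$ such that $a_\tau R_s$ is a square.
For almost all $X$, the surface $u_sX$ is generic.
Then $a_\tau u_sT$ is a Delaunay triangle of $a_\tau u_sX$. It has the same type as $T$, and hence $a_\tau u_sX\in A_F$.
\end{proof}

\begin{proof}[Proof of \cref{sets}]
Let $n=2g+1$ or $n=2g+2$ according to the component.
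Since $m\le g/50\le n/100$, the set $\Omega$ contains at least $(n/100m)^2\ge(g/50m)^2$ disjoint boxes of side $m$.
The corresponding sets $A_F$ are disjoint and scale invariant, so we may view them as subsets of $M$.
Fix one of them, call it $A$, and set
\begin{align*}
  \ell(h) = \frac{\mu(hA\setminus A)}{\mu(A)} = \frac{\nu(hA\setminus A)}{\nu(A)}
  \hspace{3mm}\text{for $h\in G$.}
\end{align*}
Since $G$ preserves $\mu$, we have $\ell(hh')\le\ell(h)+\ell(h')$.
By \cref{iso},
\begin{align}\label{ella}
  \ell(a_t) \le C|t|m^{-1/2}.
\end{align}
For $|s|\le n^{-19}$, Lemmas \ref{shear} and \ref{iso} give
\begin{align}\label{ellu}
  \ell(u_s) \le \frac{\mu(A^{10\log n}\setminus A)+\mu(E)}{\mu(A)}
  \le C\frac{\log n}{\sqrt m} + \frac{C}{nm^2}
  \le C\frac{\log n}{\sqrt m}.
\end{align}
Any $u_s$ with $|s|\le1$ is conjugate to $u_{sn^{-20}}$ by one of $a_{\pm10\log n}$.
By \eqref{ella}, the bound \eqref{ellu} therefore holds for all $|s|\le1$, with a larger constant.
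The rotation by an angle $|\theta|\le\pi/2$ is a product of three such shears, with entries $-\tan(\theta/2)$, $\sin\theta$, and $-\tan(\theta/2)$.
Every element of $K$ is a product of two such rotations.
Hence $\ell\le C(\log n)m^{-1/2}$ on $K$.
Together with \eqref{ella}, this is the assertion.
\end{proof}

\begin{proof}[Proof of \cref{main}]
Let $1\le j\le c_0g^2/(\log g)^4$, and set
\begin{align*}
  m = \Big\lfloor\frac{g}{100\sqrt j}\Big\rfloor
  \hspace{3mm}\text{and}\hspace{3mm}
  t = \frac{\sqrt m}{8C_1}.
\end{align*}
If $c_0$ is small and $g$ is large, then $t\ge\log g>4$.
By \cref{sets}, there are disjoint sets $A_1,\dots,A_{4j}\subseteq M$ of positive measure such that $\nu(hA_i\setminus A_i)\le\nu(A_i)/4$ for all $h\in Ka_tK$.
Their normalized indicator functions $f_i$ are orthonormal in $L^2(M,\nu)$ and satisfy
\begin{align*}
  \la P_tf_i,f_i\ra \ge 3/4.
\end{align*}
Let $\Theta$ be the spectral projection of $P_t$ for the interval $(1/2,1]$.
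Then $P_t\le(1+\Theta)/2$, and hence $\la\Theta f_i,f_i\ra\ge1/2$. It follows that
\begin{align*}
  \operatorname{rank}\Theta \ge \sum_i\la\Theta f_i,f_i\ra \ge 2j \ge j+1.
\end{align*}
The image of $\Theta$ consists of $K$-invariant functions, and on these we have $P_t=\vf_t(\Delta)$.
By \eqref{sph2}, the inequality $\vf_t(\lambda)>1/2$ implies $\min\{\lambda,1/4\}<1/t$, that is, $\lambda<1/t$.
Hence the spectral subspace of $\Delta$ for $[0,1/t]$ has dimension at least $j+1$. Therefore
\begin{align*}
  \lambda_j(M) \le 1/t \le C_0j^{1/4}g^{-1/2}
\end{align*}
for an absolute constant $C_0$.
For large $g$, the value $j=1$ is in the admissible range, and the right hand side is less than $1/4$ throughout that range.
By \eqref{ess}, these $\lambda_j(M)$ are eigenvalues.
\end{proof}

\begin{proof}[Proof of \cref{cover}]
An eigenfunction of mean zero on $M$ lifts to one on $M'$ with the same eigenvalue. This proves (\ref{cova}).

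For (\ref{covb}), write $\lambda_1(M)=s(1-s)$ with $s<1/2$.
Then $s\le2\lambda_1(M)\le2C_0/\sqrt g<1/4$ for large $g$.
By density, there is a real function $f$ of the required kind whose projection to the $\lambda_1(M)$-eigenspace has norm $\delta>0$.
By \eqref{sph}, $\vf_t$ is positive on $[0,1/4]$ and $\vf_t(\lambda_1(M))\ge e^{-2st}$.
Using \eqref{sph2} on $[1/4,\infty)$, we get
\begin{align*}
  \int_M(f\circ a_t)f\,d\nu = \la\vf_t(\Delta)f,f\ra \ge \delta^2e^{-2st} - 2\|f\|^2e^{-t/2}.
\end{align*}
The first term dominates as $t\to\infty$, and $2s\le4C_0/\sqrt g$.
\end{proof}

\end{document}
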